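\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\WW}{{\mathbb W}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\up}{\underline p}
\newcommand{\uz}{\underline\zeta}
\newcommand{\Id}{{\rm Id}}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\def\D{\partial}
\def\eps{\varepsilon}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title{Failure of Majda's Theorem without Block Structure,\\
and a Stability Criterion for Extreme Shocks}
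\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the uniform Lopatinski condition does not imply the nonlinear stability of shocks for conservation laws with a strictly convex entropy. In two and in three space dimensions we construct such a system, with an extreme Lax shock which is uniformly stable together with all its neighbors. Some arbitrarily small, smooth, compatible perturbations of this shock have no shock front solution on any time interval. We then give a slightly stronger spectral condition, in which outgoing waves are selected by their energy flux. It implies nonlinear stability for every extreme shock, with no assumption on multiplicities, and it holds exactly when uniform stability survives small changes of the constitutive laws. For extreme shocks with at most double characteristics, and for all fast shocks of isentropic magnetohydrodynamics (MHD), the usual condition is sufficient.
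\end{abstract}

\tableofcontents

\section{Introduction}

Majda's existence theorem for multidimensional shock fronts \cite{Ma1,Ma2} rests on two hypotheses. The first is spectral: the shock must satisfy the uniform Lopatinski condition. The second, the block structure condition, concerns the multiple characteristics of the system, and serves to construct the symmetrizers of Kreiss \cite{Kr}. It holds when the multiplicities are constant \cite{Me1}, but fails for MHD and for crystal optics. M\'etivier and Zumbrun \cite{MZ} showed that it can be weakened for symmetric systems: one may also allow totally nonglancing roots and, at each boundary frequency, one nonglancing linearly splitting double root. This covers MHD shocks with $0<|H|^2\ne\rho c^2$ on both sides; see \cite{Kw} for the nonisentropic equations. Since a convex entropy always provides symmetry, the question is whether it makes the second hypothesis unnecessary.

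The linear theory points in both directions. For symmetric systems with constant coefficients, Gu\`es, M\'etivier, Williams and Zumbrun \cite{GMWZ} proved that the uniform Lopatinski condition alone implies the maximal estimate. For variable coefficients, M\'etivier \cite{Me3} enlarged the class of admissible systems, and also gave a symmetric boundary value problem which satisfies this condition and is ill posed in Sobolev spaces. His example is the closest precedent of ours. It is linear, with a fixed boundary, prescribed coefficients and a chosen boundary condition. For a shock the boundary is free, the coefficients depend on the solution, and the boundary condition is dictated by the fluxes. To our knowledge, the question has remained open in that case.

The answer is negative, already for extreme shocks in two space dimensions; see Theorem \ref{1main}. The example couples an ordinary shock of the $p$-system to three transported fields and a static material parameter. Every frozen coefficient problem near the shock is uniformly stable. Nevertheless, smooth solutions fail to \emph{exist}, even locally. Two observations make this possible. First, the Lopatinski determinant is protected by an algebraic cancellation, $\kappa\cdot\kappa^\perp=0$, which is lost when the symbols are replaced by operators that do not commute. Second, an extreme shock has a single outgoing mode. As a consequence, when the equations are linear in the wave variables near the downstream state, each unstable mode gives an \emph{exact} linear identity for the nonlinear free boundary problem. These identities play the role of Richardson's moments for Hele-Shaw flow \cite{Ri}.

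The example shows what the Lopatinski condition overlooks. At a multiple root, a plane wave can carry energy toward the front without being a limit of modes with complex frequency. Testing the jump conditions against all such waves gives what we call the flux condition. We prove that it implies Majda's theorem for every extreme shock of every system with a strictly convex entropy, in any dimension, whatever the multiplicities and the glancing set; see Theorem \ref{2main}. It holds if and only if the shock stays uniformly stable under small changes of the system (Proposition \ref{robust}). Moreover, the usual condition suffices when the multiple roots which mix incoming and outgoing waves are double (Theorem \ref{3main}).

In Section 6 we apply these results to nonlinear Maxwell equations, and remove all restrictions on the magnetic field for fast MHD shocks. The positive results concern extreme shocks only. The counterexample is a constructed system, with $C^\infty$ fluxes and a mixed root of multiplicity four; we do not decide whether multiplicity three is enough.

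\section{Extreme shocks and outgoing modes}

In this section we recall the Lopatinski condition and introduce the flux condition. We write $\la\cdot,\cdot\ra$ for the hermitian product and $r\cdot r'$ for the bilinear one.

\subsection{Basic definitions}

In the variables $(t,y,x)\in\RR\times\RR^{d-1}\times\RR$, consider an $N\times N$ system
\begin{equation}\label{cl}
\sum_{\alpha=0}^d\D_\alpha f_\alpha(\bu)=0,\qquad \D_0=\D_t,\quad \D_d=\D_x,
\end{equation}
with smooth fluxes and an entropy whose Hessian is positive definite. In entropy variables, $f_\alpha=\nabla\Phi_\alpha$. The matrices $A_\alpha=\Phi_\alpha''$ are real symmetric, and $A_0>0$.

\begin{defi}
A planar shock with states $\underline\bu^\pm$ in $\pm(x+\sigma t)>0$ is extreme if $A_d+\sigma A_0$ is positive definite at $\underline\bu^-$, and is invertible with exactly one negative eigenvalue at $\underline\bu^+$.
\end{defi}

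These are the Lax $1$-shocks; $N$-shocks reduce to them by reflection. The state $\underline\bu^-$ is upstream and $\underline\bu^+$ is downstream.

A \emph{shock front solution} is a weak solution which is $C^1$ up to the boundary on each side of a $C^1$ front $x=\varphi(t,y)$. Smooth data $(\bu_0^\pm,\varphi_0)$ are \emph{compatible} if the equations and the jump conditions can be solved to infinite order at $t=0$. We call the shock \emph{nonlinearly stable} if the conclusion of Majda's theorem holds: for $s$ large, every compatible $H^\infty$ perturbation which is small enough in $H^{s+2}$ has, on some time interval, a unique shock front solution with $\bu^\pm-\underline\bu^\pm\in H^s$ and $\varphi+\sigma t\in H^{s+1}$.

\subsection{The Lopatinski condition}

The frozen coefficient problems depend on $p=(\bu^-,\bu^+,d\varphi)$. We denote by $\up$ the value of $p$ for the given shock, and we do not require nearby $p$ to satisfy the jump conditions. Let $\nu=(-\D_t\varphi,-\D_y\varphi,1)$ be the conormal. With all matrices evaluated at $\bu^+$, put $S=A_0$, $A=\sum\nu_\alpha A_\alpha$, and
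\begin{equation}\label{GX}
G=A^{-1}\Big((\tau-i\gamma)S+\sum_{j=1}^{d-1}\eta_jA_j\Big),\qquad
X=(\tau-i\gamma)[f_0]+\sum_{j=1}^{d-1}\eta_j[f_j].
\end{equation}
Here $\zeta=(\tau,\eta,\gamma)$ lies in the half sphere $S^d_+=\{|\zeta|=1,\ \gamma>0\}$ or in its closure. The upstream perturbation needs no boundary condition. When it vanishes, the downstream problem reads
\begin{equation}\label{ode}
\D_xu+iGu=f\quad(x>0),\qquad u(0)\in\CC h,\quad h=A^{-1}X .
\end{equation}
Note that $h$ is real when $\gamma=0$. This is the only special property of $h$ used in the construction of symmetrizers.

If $Gr=\mu r$, the imaginary part of $\la AGr,r\ra$ gives
\begin{equation}\label{flux}
\im\mu\ \la Ar,r\ra=-\gamma\la Sr,r\ra .
\end{equation}
For $\gamma>0$, the number of eigenvalues of $G$ in $\{\im\mu>0\}$ is the number of negative eigenvalues of $A$, which is one. Let $\EE_+=\CC r$ be the corresponding eigenspace. Since $AG$ is a symmetric matrix, $u\mapsto r\cdot Au$ is a left eigenvector of $G$. Its kernel is the stable space $\EE_-$. The Lopatinski determinant of $\EE_-$ and $h$ therefore reduces to a single product, as is well known for extreme shocks (see \cite{BT}).

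\begin{defi}\label{ulc}
The shock satisfies the uniform Lopatinski condition, or is uniformly stable, if there is $c>0$ such that for all $p$ in a neighborhood of $\up$, all $\zeta\in S^d_+$ and all $r\in\EE_+(p,\zeta)$,
\begin{equation}\label{lop}
|r\cdot Ah|\ge c|r| .
\end{equation}
\end{defi}

\subsection{The flux condition}

\begin{defi}
An outgoing mode at $(p,\zeta)$, $\gamma\ge0$, is a vector $r\ne0$ such that $Gr=\mu r$ with $\im\mu\ge0$, and $\la Ar,r\ra\le0$. A real eigenvalue of $G$ is mixed if $\la Ar,r\ra$ takes both signs on its eigenspace.

The flux condition holds if $r\cdot Ah\ne0$ for every $\zeta\in\overline S{}^d_+$ and every outgoing mode $r$ at $(\up,\zeta)$.
\end{defi}

\begin{lem}\label{modes}
i) If $G(p,\zeta)$ has no mixed eigenvalue, the outgoing modes span one line. If the shock is uniformly stable and $p$ is close to $\up$, they satisfy \eqref{lop}.

ii) If $G(p,\zeta)$ has a mixed eigenvalue, this eigenvalue is semi-simple and its eigenspace contains all the outgoing modes.
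\end{lem}

\begin{proof}
For $\gamma>0$ this follows from \eqref{flux}. Let $\gamma=0$, so that $AG$ is hermitian. Limits of unit vectors of $\EE_+$ as $\gamma\to0$ are outgoing modes, and inherit \eqref{lop}.

Suppose that $r,r'$ are independent outgoing modes, with eigenvalues $\mu,\mu'$. Since $A$ cannot be nonpositive on a plane, $\la Ar,r'\ra\ne0$. But $(\mu-\overline{\mu'})\la Ar,r'\ra=0$, so $\mu=\mu'$ is real. Nor is $A$ nonnegative on the span of $r$ and $r'$, by the Cauchy--Schwarz inequality. Thus $\mu$ is mixed. This proves i), and the last assertion of ii), since the eigenspace of a mixed eigenvalue contains two independent outgoing modes.

The form $A$ is positive definite on the $A$-orthogonal of a negative vector. It is therefore nondegenerate on $\ker(G-\mu)$ when $\mu$ is mixed. The range of $G-\mu$ is the $A$-orthogonal of this kernel, so the two are complementary.
\end{proof}

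Limits of unit outgoing modes are outgoing. By compactness, the flux condition persists under small changes of the matrices and of $h$, and it implies the uniform Lopatinski condition. The converse takes the following form.

\begin{prop}\label{robust}
An extreme shock satisfies the flux condition if and only if it is uniformly stable for all systems which admit this shock and whose potentials $\Phi_\alpha$ are sufficiently $C^2$-close to the given ones.
\end{prop}

\begin{proof}
It remains to treat a uniformly stable shock for which the flux condition fails. By Lemma \ref{modes}, it fails at $\gamma=0$, for a mode $r$ with real eigenvalue $\mu$. Replacing $r$ by its real or imaginary part, we may take $r$ real, with $|r|=1$. By a change of frame we assume that $\sigma=0$. Choose $\alpha\le d-1$ such that the component $\zeta_\alpha$ of $(\tau,\eta)$ is not zero. Add to $\Phi_\alpha$ the product of $\eps$ and a function supported near $\underline\bu^+$, with zero gradient and Hessian $\Id-r\otimes r$ at that point. The shock, $A$ and $h$ are unchanged, while $A(G-\mu)$ is replaced by
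$$A(G-\mu)+\eps\zeta_\alpha(\Id-r\otimes r).$$
For small $\eps\ne0$ its kernel is $\CC r$. Thus $r$ is an outgoing mode whose eigenvalue is not mixed, and $r\cdot Ah=0$. By Lemma \ref{modes}, the shock is not uniformly stable for the new system.
\end{proof}

\section{A uniformly stable shock which does not persist}

In Sections 3 and 4, $\sigma=1/4$. The space variables are $(x,y)$ if $d=2$ and $(x,y,z)$ if $d=3$.

\subsection{Equations}

The unknowns are $U=(q,u_1,u_2,v_1,v_2,w)\in\RR^6$ and a small parameter $a$, with $a\in\RR^2$ if $d=2$ and $a\in\RR$ if $d=3$. Put
$$
Y=(a_1\D_t,\,a_2\D_t)\quad(d=2),\qquad Y=(\D_z,\,a\D_t)\quad(d=3),
$$
and $Y^\perp=(-Y_2,Y_1)$. Define the linear operator
\begin{equation}\label{L}
LU=\begin{pmatrix}
\D_tq+\D_xu_1+\D_yu_2+Y\cdot v\\
\D_tu_1+\D_xq\\
\D_tu_2+\D_yq\\
(\D_t-2\D_y)v+Yq+Y^\perp w\\
(\D_t-2\D_y)w+Y^\perp\cdot v
\end{pmatrix}.
\end{equation}
It has the form $L=M(a)\D_t+C(\D)$. The matrix $M(a)=\Id+B(a)$ is symmetric, $B$ is linear in $a$, and $C(\D)=C_x\D_x+C_y\D_y+C_z\D_z$ has constant symmetric coefficients ($C_z=0$ if $d=2$).

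We now introduce the nonlinearity. Choose a smooth convex function $P$ with
$$P(\rho)=\rho\ \text{ near }0,\qquad P(-1)=-\sigma^2,\qquad 0<c_0\le P'\le1 .$$
Choose a smooth convex $\Psi$, vanishing near $0$, with $\Psi''\le c_0/2$ and $\Psi'(-1)\neq0$. Define $K$ by $K\Psi'(-1)=1-\sigma^2$, and let
$$
e(\rho,n)=\int_0^\rho P+\frac{n^2}2+\Psi(\rho+Kn)-\Psi(\rho).
$$
The Hessian of $e$ is bounded, and is at least ${\rm diag}(c_0/2,1)$. With $e^*$ its Legendre transform, put
$$\Gamma(U)=e^*(q,w)-\tfrac12(q^2+w^2).$$
Then $\Gamma$ vanishes near $U=0$, and $\Id+\Gamma''$ is uniformly positive. The system of conservation laws is
\begin{equation}\label{sys}
\D_tZ+C(\D)U=0,\qquad \D_ta=0,\qquad Z=M(a)U+\nabla\Gamma(U).
\end{equation}
Let $U^-=(-\sigma^2,\sigma,0,0,0,1-\sigma^2)$. Since $\nabla e(-1,0)=(-\sigma^2,1-\sigma^2)$, the vector $\ell=\nabla\Gamma(U^-)$ is given by
\begin{equation}\label{ell}
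\ell\cdot U=-(1-\sigma^2)(q+w).
\end{equation}

\begin{lem}\label{shock}
The system \eqref{sys} has a strictly convex entropy on a convex open set of states $(Z,a)$ containing those with $(U,a)=(U^-,0)$ and $(U,a)=(0,0)$. These two states, in $x<-\sigma t$ and $x>-\sigma t$ respectively, form an extreme shock which satisfies the entropy inequality.
\end{lem}

\begin{proof}
For $|a|$ small, $U\mapsto\frac12M(a)U\cdot U+\Gamma(U)$ is uniformly convex. Its Legendre transform $E(Z,a)$ satisfies $\nabla_ZE=U$. Hence $E+R|a|^2$ is an entropy, with fluxes $\frac12C_jU\cdot U$. For $Z$ in any given ball, its Hessian is positive definite when $R$ is large.

When $a=0$, $v=0$ and the last component $n$ of $Z$ vanishes, solutions depending on $(t,x)$ obey the $p$-system
$$\D_t\rho+\D_xu_1=0,\qquad\D_tu_1+\D_xP(\rho)=0,$$
where $\rho$ is the first component of $Z$. The two states are $(\rho,u_1)=(-1,\sigma)$ and $(0,0)$. They satisfy the jump conditions with speed $-\sigma$. The shock is compressive and $P$ is convex, which gives the entropy inequality. The normal speeds of \eqref{sys} are $0$ and the simple speeds $\pm\sqrt{P'(\rho)}$. Since $P'(-1)<\sigma^2<P'(0)$, the shock is extreme.
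\end{proof}

\subsection{Uniform stability}

\begin{prop}\label{stable}
The shock of Lemma \ref{shock} is uniformly stable.
\end{prop}

\begin{proof}
We write $o(1)$ for quantities which tend to $0$ as $p\to\up$, uniformly in $\zeta\in S^d_+$. Let $\mu$ be the eigenvalue of $G$ with $\im\mu>0$. Let $k$ be the complex covector $(\tau-i\gamma,\eta,0)-\mu\nu$, with components $k_t,k_x,k_y$ and, if $d=3$, $k_z$. Then $|k|\ge c$ and
\begin{equation}\label{imk}
\im k=-\gamma\,dt-(\im\mu)\,\nu,\qquad \nu=\sigma\,dt+dx+o(1).
\end{equation}
The space $\EE_+$ is the left kernel of the symbol of the linearized conservation laws at $k$, and this does not depend on the choice of unknowns. Near the downstream state $\Gamma=0$. In the unknowns $(U,a)$, the symbol is therefore block triangular, with diagonal blocks $L(k)$ and $k_t\Id$, and off-diagonal block $k_t\D_a(B(a)U)$. As $k_t\neq0$, the space $\EE_+$ is spanned by a vector $(r,r_a)$ with
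$$L(k)r=0,\qquad r_a=o(1)|r| .$$
Write $r=(q,u_1,u_2,v,w)$. Let $\omega=k_t-2k_y$, and let $\kappa$ be the symbol of $Y$ at $k$.

{\bf a)} The imaginary part of $\la L(k)r,r\ra=0$ gives $\la L(\nu)r,r\ra<0$. Since $L(\nu)=\sigma\Id+C_x+o(1)$, this implies $|r|^2/5\le2|q||u_1|$. Thus $|q|\ge|r|/10$.

{\bf b)} The last two equations of $L(k)r=0$ are
$$\omega v+\kappa q+\kappa^\perp w=0,\qquad \omega w+\kappa^\perp\cdot v=0 .$$
Because $\kappa^\perp\cdot\kappa=0$, they imply $(\omega^2-\kappa\cdot\kappa)w=0$. By \eqref{imk}, $\im\omega\le-c(\gamma+\im\mu)$ and $\im\kappa=o(1)(\gamma+\im\mu)$. The matrix
$\left(\begin{smallmatrix}\omega+\kappa_1&\kappa_2\\ \kappa_2&\omega-\kappa_1\end{smallmatrix}\right)$
has negative definite imaginary part, so its determinant $\omega^2-\kappa\cdot\kappa$ is not zero. Hence $w=0$.

{\bf c)} We have $k_xq=-k_tu_1$, $k_yq=-k_tu_2$ and, if $d=3$, $k_zq=-\omega v_1$. By a), $|k|\le C|k_t|$.

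{\bf d)} The jump conditions hold up to $o(1)$, so
$$X=\sum k_\alpha[f_\alpha]+o(1)|k|=\big(-L(k)U^--k_t\ell,\ 0\big)+o(1)|k| .$$
Since $L(k)$ is symmetric, \eqref{ell} and b) give
$$(r,r_a)\cdot X=(1-\sigma^2)\,k_t\,q+o(1)|k||r| .$$
With a) and c), this proves \eqref{lop}.
\end{proof}

\begin{rem}\label{fails}
The flux condition fails. For $a=0$ and $k=2\,dt+\sqrt3\,dx+dy$, the kernel of $L(k)$ has dimension four and contains
$r=(1,-\frac{\sqrt3}2,-\frac12,0,0,-1)$. This vector satisfies $\la(\sigma\Id+C_x)r,r\ra=\frac34-\sqrt3<0$ and $\ell\cdot r=0$.
\end{rem}

\subsection{Compatible data}

Let $a_0\in C_0^\infty(\RR^d)$ be small, independent of $x$ for $|x|\le1$, with $a_0(0)=0$. We keep the upstream state $U=U^-$, which solves \eqref{sys} for any $a=a_0$. On the front $x=-\sigma t$, the jump conditions are then equivalent to the downstream trace being
$$U_0=\sigma\big(\sigma M(a_0)+C_x\big)^{-1}B(a_0)U^- .$$
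Define $U_{k+1}=-(\sigma M(a_0)+C_x)^{-1}(C_y\D_y+C_z\D_z)U_k$. By Borel's lemma there is $U^{a_0}\in C_0^\infty(\RR^d)$ with Taylor series $\sum x^kU_k/k!$ at $x=0$. One can choose $U^{a_0}\to0$ when $a_0\to0$ in $C_0^\infty$. The function $U^{a_0}(x+\sigma t,\cdot)$ satisfies the jump conditions, and solves the equations to infinite order on the front.

Let $\cF$ be the Fr\'echet space of smooth functions $\RR^d\to\RR^6$ supported in the part $\{x\ge0\}$ of the closed unit ball. Its elements are flat at $x=0$. Hence, for every $g\in\cF$, the following data are compatible:
\begin{equation}\label{data}
a=a_0,\qquad U=U^-\ \text{ for }x<0,\qquad U=U^{a_0}+g\ \text{ for }x>0 .
\end{equation}

\begin{theo}[First Main Theorem]\label{1main}
Let $d=2$ or $d=3$. The system \eqref{sys} has a strictly convex entropy, and the extreme shock of Lemma \ref{shock} satisfies the uniform Lopatinski condition. There are functions $a_0$, arbitrarily small in $C_0^\infty$, such that for all $g$ outside a meagre subset of $\cF$, the compatible data \eqref{data} have no shock front solution in any neighborhood of the origin in $\{t\ge0\}$.

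In particular, the shock is not nonlinearly stable.
\end{theo}

\section{Proof of nonexistence}

Let $\Omega=\{t\ge0,\ x\ge-\frac3{10}t\}$. For a test function $\theta$ on $\RR^{1+d}$ with values in $\CC^6$, put
$$\Lambda_\theta(g)=\int_{x>0}M(a_0)g\cdot\theta|_{t=0}\,.$$

\subsection{An exact identity}

\begin{lem}\label{moment}
Suppose that the data \eqref{data} have a shock front solution near the origin. Then there are a neighborhood $\mathcal O$ of the origin and a constant $C$ such that
\begin{equation}\label{mom}
|\Lambda_\theta(U^{a_0}+g-U^-)|\le C\,\|L\theta\|_{L^1(\Omega)}
\end{equation}
for all $\theta\in C_0^\infty(\mathcal O)$ with $\ell\cdot\theta\equiv0$. Here $L$ is taken with $a=a_0$.
\end{lem}

\begin{proof}
The equation $\D_ta=0$ gives $a=a_0$. At the origin the two traces are those of the planar shock, so $\D_t\varphi(0)=-\frac14$. Moreover $\varphi=0$ at $t=0$. Near the origin, therefore, the downstream region lies in $\Omega$, and $\nabla\Gamma(U)=0$ there.

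Upstream, $U'=U-U^-$ vanishes at $t=0$ and solves the symmetric system $(M+\Gamma''(U))\D_tU'+C(\D)U'=0$, which has $C^1$ coefficients. The front is spacelike for this system near the origin, because the shock is extreme. By the local energy estimate, $U'=0$ upstream near the origin.

Let $\mathbf 1_+$ be the indicator function of the downstream region. We have shown that, near the origin, $\nabla\Gamma(U)=\ell-\ell\,\mathbf 1_+$. Thus \eqref{sys} becomes
$$\D_t\big(MU'-\ell\,\mathbf 1_+\big)+C(\D)U'=0$$
in the weak sense. If $\ell\cdot\theta\equiv0$, the term containing $\mathbf 1_+$ drops out of the weak formulation, which reads
$$\Lambda_\theta(U^{a_0}+g-U^-)=-\int_{t>0}U'\cdot L\theta .$$
Since $U'$ is bounded and supported in $\Omega$, \eqref{mom} follows.
\end{proof}

\subsection{Wave packets}

We use the following model coefficients, which depend on a large parameter $m$ and a larger frequency $\lambda$:
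\begin{equation}\label{model}
\begin{aligned}
d=2:&\quad a=\delta\,(\cos my,\,-\sin my), &&\delta=\sqrt5\,m/(2\lambda);\\
d=3:&\quad a=\beta z, &&\lambda=m^2,\quad\beta>0\ \text{fixed}.
\end{aligned}
\end{equation}
The next result is proved in Appendix A by explicit computation.

\begin{lem}\label{packet}
If $m/\lambda$ is small enough, there is a smooth solution on $\RR^{1+d}$ of $L\theta=0$, $\ell\cdot\theta=0$, with coefficient \eqref{model}, of the form
$$\theta(\mathbf x)=e^{i\lambda(2t+\sqrt3x+y)}\,\Theta(m\mathbf x),\qquad \mathbf x\in\RR^{1+d}.$$
The first component of $\Theta(0)$ is $1$. With constants independent of $m$ and $\lambda$,
$$|\Theta(\mathbf x)|\le C_k(1+|\mathbf x|)^{-k}\ \text{ on }\Omega\text{ for all }k,\qquad |\nabla\Theta(\mathbf x)|\le C\ \text{ for }|\mathbf x|\le1 .$$
\end{lem}

Let $\chi\in C_0^\infty(\RR^{1+d})$ be supported in the unit ball and equal to $1$ near $0$. Since $L\theta=0$, the function $L\big(\chi(\sqrt m\,\mathbf x)\theta\big)$ is supported where $|m\mathbf x|\ge c\sqrt m$. Hence
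\begin{equation}\label{error}
\big\|L\big(\chi(\sqrt m\,\mathbf x)\theta\big)\big\|_{L^1(\Omega)}\le m^{-n(m)},\qquad n(m)\to+\infty\ \text{ as }m\to\infty,
\end{equation}
where the exponent $n(m)$ can be chosen independent of $\lambda$.

\subsection{Proof of Theorem \ref{1main}}

{\bf a)} We choose $a_0$ and a sequence of test functions. Let $m_j=100^j$ and $\eps_j=m_j^{-n(m_j)}$, for $j\ge J$ with $J$ large. Let $\chi_1\in C_0^\infty((-2,2))$ be equal to $1$ on $[-1,1]$.

If $d=3$, put $\lambda_j=m_j^2$, $y_j=0$ and
$$a_0=\beta z\,\chi_1(x)\chi_1(y)\chi_1(z).$$
This tends to $0$ in $C_0^\infty$ as $\beta\to0$.

If $d=2$, put $\lambda_j=m_j^{\sqrt{n(m_j)}}$, $y_j=2^{-j}$, $\delta_j=\sqrt5\,m_j/(2\lambda_j)$ and
$$a_0=\chi_1(x)\sum_{j\ge J}\delta_j\,\chi_1\big(\sqrt{m_j}(y-y_j)\big)\big(\cos m_j(y-y_j),\,-\sin m_j(y-y_j)\big).$$
The terms have disjoint supports, and $\delta_j=O(m_j^{-k})$ for all $k$. Thus $a_0$ is smooth, $a_0(0)=0$, and $a_0\to0$ in $C_0^\infty$ as $J\to\infty$.

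In both cases, let $\theta_j$ be the function $\chi(\sqrt m\,\mathbf x)\theta$ with parameters $(m_j,\lambda_j)$, translated by $y_j$ in the variable $y$. On its support, $a_0$ is equal to the translated model coefficient. The supports shrink to the origin, and by \eqref{error},
\begin{equation}\label{small}
\ell\cdot\theta_j\equiv0,\qquad\|L\theta_j\|_{L^1(\Omega)}\le\eps_j,\qquad \eps_j=O(\lambda_j^{-k})\ \text{ for all }k .
\end{equation}

{\bf b)} The functionals $\eps_j^{-1}\Lambda_{\theta_j}$ are not equicontinuous on $\cF$. Indeed, let $g_0\ge0$ be a nonzero smooth function on $\RR^d$, supported in $\{x>0\}$. By Lemma \ref{packet}, if its support is close enough to $0$, the first component of $\Theta|_{t=0}$ has real part at least $1/2$ there. Let $g_j$ be $M(a_0)^{-1}$ times the translate by $y_j$ of
$$e^{-i\lambda_j(\sqrt3x+y)}\,g_0(m_j\,\cdot)\ (1,0,\dots,0).$$
Then $|\Lambda_{\theta_j}(g_j)|\ge c\,m_j^{-d}\ge c\,\lambda_j^{-d}$, while $\|g_j\|_{H^s}\le C_s\lambda_j^s$ for every $s$. Taking real or imaginary parts, the claim follows from \eqref{small}.

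{\bf c)} By the Banach--Steinhaus theorem, the subspace
$$\cF_0=\Big\{g\in\cF:\ \sup_j\,\eps_j^{-1}|\Lambda_{\theta_j}(g)|<\infty\Big\}$$
is meagre. If shock front solutions exist near the origin for both $g$ and $g'$, then \eqref{mom} and \eqref{small} show that $g-g'\in\cF_0$. The set of $g$ for which a solution exists is therefore contained in a translate of $\cF_0$. With Lemma \ref{shock} and Proposition \ref{stable}, this proves the theorem. \qed

\begin{rem}
The regularity of the solution was used only in the first two paragraphs of the proof of Lemma \ref{moment}. Thus, for generic $g$, there is not even a weak solution near the origin which is small on some measurable subset of $\Omega$ and equal to $U^-$ elsewhere.
\end{rem}

\section{Smooth Kreiss symmetrizers for extreme shocks}

We return to the general framework of Section 2, in any dimension.

\subsection{Symmetrizers and nonlinear stability}

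\begin{defi}\label{sym}
A Kreiss symmetrizer near $(\up,\uz)$ is an invertible hermitian matrix $\Sigma(p,\zeta)$, smooth up to $\gamma=0$, such that
\begin{equation}\label{kreiss}
\im(\Sigma G)=\gamma E+b\,\pi^*\pi,\qquad \la\Sigma h,h\ra>0 .
\end{equation}
Here $E$ is smooth and positive definite, $\pi$ is a smooth linear form, and $b$ is a smooth function, either positive or identically zero.
\end{defi}

We rely on the following known result.

\begin{theo}[Majda]\label{majda}
If there is a Kreiss symmetrizer near $(\up,\uz)$ for every $\uz\in\overline S{}^d_+$, the extreme shock is nonlinearly stable.
\end{theo}

This is the theorem of \cite{Ma1,Ma2}, in the form given in \cite{Me2}; see also \cite{BS}. Block structure enters its proof only through the existence of symmetrizers for the linearized transmission problem and its adjoint. It is used in the same way in \cite[Remark 5.9 and Corollary 7.3]{MZ}.

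Those symmetrizers are obtained from $\Sigma$ as follows. Let $A^->0$ be the upstream normal matrix. After reflection of the upstream side, $\widetilde\Sigma={\rm diag}(RA^-,\Sigma)$ is a symmetrizer of the doubled symbol $\widetilde G$. For $R$ large, it is positive on the $(N+1)$-dimensional space of traces allowed by the linearized jump conditions. For $\gamma>0$ it is negative on the $(N-1)$-dimensional stable space, so it has exactly $N+1$ positive eigenvalues. Hence $-\widetilde\Sigma^{-1}$ is positive on the orthogonal complement of the space of traces. Since
$\im(-\widetilde\Sigma^{-1}\widetilde G^*)=\widetilde\Sigma^{-1}\,\im(\widetilde\Sigma\widetilde G)\,\widetilde\Sigma^{-1}$,
it serves for the adjoint problem.

All our symmetrizers have the form $\Sigma=-A+R\,\Sigma_1$, with $\la\Sigma_1h,h\ra>0$ at the base point and $R$ large. Note that $\im(-AG)=\gamma S$. At the base point, $\det\Sigma$ is a nonzero polynomial in $R$. Thus only the identity in \eqref{kreiss} needs to be checked, on a neighborhood which may depend on $R$.

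\subsection{Arbitrary multiplicities}

\begin{prop}\label{local}
If $r\cdot Ah\ne0$ for every outgoing mode $r$ at $(\up,\uz)$, there is a Kreiss symmetrizer near $(\up,\uz)$.
\end{prop}

\begin{proof}
{\bf a)} Suppose that $G(\up,\uz)$ has an eigenvalue $\mu$ with $\im\mu>0$. It is simple, by continuity from $\gamma>0$. So it extends smoothly, together with an eigenvector $r$, which is outgoing by \eqref{flux}. The form $\pi u=r\cdot Au$ satisfies $\pi G=\mu\pi$ and $\pi h\ne0$. With $\Sigma_1=\pi^*\pi$ we get
$$\im(\Sigma G)=\gamma S+R\,(\im\mu)\,\pi^*\pi .$$

{\bf b)} Otherwise $\underline\gamma=0$, and the real matrix $\underline G=G(\up,\uz)$ has real spectrum. At the base point, let $\VV\subset\RR^N$ be the span of the vectors $\underline G^jh$, $j\ge0$, and let $\WW$ be its $A$-orthogonal. Both spaces are invariant, since $A\underline G$ is symmetric.

Every eigenvector $r\in\WW$ satisfies $r\cdot Ah=0$. By assumption it is not outgoing, so $\la Ar,r\ra>0$. Choose such an eigenvector, pass to its $A$-orthogonal in $\WW$, which is again invariant, and repeat. This shows that $A$ is positive definite on $\WW$. Hence $\RR^N=\VV\oplus\WW$, and $A$ must take a negative value on $\VV$.

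Thus there is a real polynomial $Q$ such that $\la AQ(\underline G)h,Q(\underline G)h\ra<0$. Put
$$\Sigma_1=-Q(G)^*A\,Q(G).$$
Since $Q(G)$ commutes with $G$,
$$\im(\Sigma G)=\gamma\big(S+R\,Q(G)^*S\,Q(G)\big).\qedhere$$
\end{proof}

With Theorem \ref{majda} and Proposition \ref{robust}, this gives the following.

\begin{theo}[Second Main Theorem]\label{2main}
Consider an extreme shock of a system of conservation laws with a strictly convex entropy, in any space dimension. If it satisfies the flux condition, it is nonlinearly stable. Equivalently, it is nonlinearly stable whenever it is uniformly stable and remains so under all $C^2$-small changes of the potentials $\Phi_\alpha$ which preserve the shock.
\end{theo}

\begin{rem}
The linear algebra in b) is a case of Pontryagin's theorem on invariant nonpositive subspaces; see \cite{GLR}. For solutions of $\D_xu+iGu=0$, the form $\Sigma_1$ is, up to sign, the energy flux of $Q(i\D_x)u$. The construction is thus close in spirit to Blokhin's dissipative integrals \cite{BT}. It needs no block reduction and no analysis of glancing.
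\end{rem}

\subsection{Double roots and resolved roots}

By Lemma \ref{modes}, the two spectral conditions can differ only at mixed eigenvalues. We give two cases in which the Lopatinski condition is enough.

\begin{defi}
A mixed eigenvalue of $G(\up,\uz)$ is resolved if a dense subset of its real eigenvectors with $\la Ar,r\ra<0$ consists of limits of eigenvectors $r_n$ of $G(p_n,\zeta_n)$, where $(p_n,\zeta_n)\to(\up,\uz)$ and $r_n$ spans the eigenspace of a real eigenvalue.
\end{defi}

\begin{theo}[Third Main Theorem]\label{3main}
Consider a uniformly stable extreme shock. If every mixed eigenvalue of every $G(\up,\uz)$ is double or resolved, the shock is nonlinearly stable. In particular, this is so if the characteristics at $\underline\bu^+$ are at most double.
\end{theo}

\begin{proof}
We construct a symmetrizer near each $(\up,\uz)$. If there is no mixed eigenvalue, Lemma \ref{modes} and Proposition \ref{local} apply.

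{\bf a)} Suppose that the mixed eigenvalue is resolved. The approximating vectors $r_n$ are outgoing for $n$ large, and their eigenvalues are not mixed. By Lemma \ref{modes} they satisfy \eqref{lop}. By density, so do all real outgoing modes at $(\up,\uz)$. If a complex outgoing mode had $r\cdot Ah=0$, its real or imaginary part would be a real outgoing mode with the same property. Hence Proposition \ref{local} applies.

{\bf b)} Suppose that the mixed eigenvalue $\underline\mu$ is double. We drop the normalization $|\zeta|=1$. Let $\EE(p,\zeta)$ be the invariant plane of the eigenvalues near $\underline\mu$. For $\gamma=0$, it has a smooth real basis $V$ with $V^*AV={\rm diag}(1,-1)$. Since $V^*AGV$ is symmetric, the matrix of $G$ in this basis has the form
$$\mu_0\,\Id+\begin{pmatrix}s&b\\-b&-s\end{pmatrix},$$
with $\mu_0,s,b$ real, and $s=b=0$ at the base point. There $(G-\underline\mu)V=0$, so the $\tau$-derivative of $V^*A(G-\underline\mu)V$ is $V^*SV>0$. This gives $|\D_\tau b|<\D_\tau s$. We take $(p,\eta,s)$ as local coordinates. When $|b|<|s|$, the two eigenvalues are real and distinct, and the outgoing eigenvector is
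\begin{equation}\label{vec}
(\varsigma,1),\qquad\text{where }\ \frac bs=-\frac{2\varsigma}{1+\varsigma^2},\quad|\varsigma|<1 .
\end{equation}

Assume first that $b|_{s=0}$ takes values $b_n\ne0$ at points $(p_n,\eta_n)$ converging to the base point. For a real $\vartheta\neq0$, at the points $(p_n,\eta_n,\vartheta b_n)$ the ratio $b/s$ converges to $\vartheta^{-1}+\D_sb$. This limit can be any real number but one. By \eqref{vec}, $\underline\mu$ is resolved, and a) applies.

{\bf c)} In the remaining case, $b=s\tilde b$ near the base point, with $\tilde b$ smooth and $|\tilde b|<1$. For $\gamma=0$, the plane $\EE$ then has a smooth, real, $A$-orthogonal basis of eigenvectors $e_\pm$, with $\la Ae_-,e_-\ra<0$. The eigenvalue $\mu_-(p,\tau,\eta)$ of $e_-$ is simple for $s\neq0$. By Lemma \ref{modes} and continuity, $e_-\cdot Ah\ne0$ at the base point.

Extend $e_\pm$ to a smooth basis of $\EE$ for $\gamma\ge0$. Let $\pi$ be the linear form which equals $1$ on $e_-$, and vanishes on $e_+$ and on the complementary invariant space of $G$. For $\gamma=0$, $\pi u=e_-\cdot Au/(e_-\cdot Ae_-)$. Thus $\pi h\ne0$, and
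$$\pi G=\mu_-\pi+\gamma\pi_1,$$
where $\pi_1$ is smooth and vanishes on the complementary space. Differentiate this identity in $\gamma$ and in $\tau$ at the base point, and restrict to $\EE$, on which $G$ is scalar. Since $\D_\gamma G=-i\D_\tau G=-iA^{-1}S$, we find
$$\pi_1=-i(\D_\tau\mu_-)\,\pi,\qquad \D_\tau\mu_-=\frac{\la Se_-,e_-\ra}{\la Ae_-,e_-\ra}<0 .$$
With $\Sigma_1=\pi^*\pi$, we get $\im(\Sigma G)=\gamma\big(S+R\,\im(\pi^*\pi_1)\big)$. The last factor is at least $S$ at the base point, hence positive nearby.
\end{proof}

\begin{rem}
For extreme shocks, this removes from the double root theorem of \cite[Section 6]{MZ} the assumptions of linear splitting and nonglancing, and all regularity assumptions on the other roots.
\end{rem}

\section{Applications}

\subsection{Nonlinear Maxwell equations}

Consider
\begin{equation}\label{maxwell}
\D_tB+{\rm curl}\,E=0,\qquad\D_tD-{\rm curl}\,H=0,\qquad(H,E)=\nabla W(B,D),
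\end{equation}
where $W''>0$. For a nonzero real frequency, the spatial part of the symmetric symbol has two positive, two negative and two zero eigenvalues. By the law of inertia, all characteristics are at most double. Theorem \ref{3main} gives the following, with no assumption on the optic axes.

\begin{cor}
Every uniformly stable extreme shock of \eqref{maxwell} is nonlinearly stable.
\end{cor}

\subsection{Fast MHD shocks}

We use the symmetric form of isentropic MHD and the jump conditions of \cite[Section 7]{MZ}, where the propagation of ${\rm div}\,H=0$ is also proved. A noncharacteristic fast Lax shock is extreme. The jump conditions are real, so the downstream problem has the form \eqref{ode} with $h$ real for $\gamma=0$. Thus Section 5 applies.

\begin{cor}
Every noncharacteristic fast MHD shock which satisfies the uniform Lopatinski condition of Definition \ref{ulc} is nonlinearly stable, whatever the magnetic fields $H^\pm$.
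\end{cor}

\begin{proof}
At the downstream state, let $c$ be the sound speed, $u$ the velocity in the frame of the shock, and $b=H/\sqrt\rho$. Let $n$ be the unit normal to the front. Consider a real plane wave with unit wave vector $k$ and frequency $\omega$ relative to the fluid. If $\omega\ne0$, it is determined by its velocity component $\dot u$, which solves
\begin{equation}\label{Q}
\omega^2\dot u=\big((b\cdot k)^2\,\Id+k\otimes m+m\otimes k\big)\dot u,\qquad
m=\tfrac12(c^2+|b|^2)k-(b\cdot k)b .
\end{equation}
The determinant of this matrix is $c^2(b\cdot k)^4$.

The root $\omega=0$ is simple unless $b\cdot k=0$, in which case it has multiplicity five. At the wave vector $k+\eps n$, these five roots are $0$, the Alfv\'en roots and the slow roots. They all satisfy $|\omega|\le|\eps\,b\cdot n|$; see \cite[Appendix A]{MZ}. By first order perturbation theory, $A\ge(u\cdot n-|b\cdot n|)S$ on the eigenspace. For a fast shock $u\cdot n>|b\cdot n|$, so this root is not mixed.

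A root $\omega\ne0$ is at most double unless $m=0$, that is, unless $b=\pm ck$. At such a point, the map $b\mapsto m$ has differential $\mp c\,\Id$. Varying $b$, we can therefore obtain $m=\eps\hat m$ for any unit vector $\hat m\ne\pm k$ and small $\eps>0$. The matrix in \eqref{Q} then has a simple eigenvalue with eigenvector $k+\hat m$. As $\eps\to0$, the corresponding plane wave converges to the one with $\dot u=k+\hat m$ at the triple root. The lines $\RR(k+\hat m)$ are dense among the lines of $\RR^3$. Hence the triple root is resolved whenever it is mixed, and Theorem \ref{3main} applies.
\end{proof}

\appendix
\section{Appendix A. Construction of the wave packets}

We prove Lemma \ref{packet}.

\subsection{Exact modes}

We look for solutions $e^{i(\tau t+\xi x+\eta y)}W$ of $L\theta=0$, with $\eta$ real and $\tau,\xi$ complex, where
$$W=\big(\psi,\ -\xi\psi/\tau,\ -\eta\psi/\tau,\ v,\ -\psi\big)$$
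and $\psi$ does not depend on $(t,x,y)$. Then $\ell\cdot W=0$, and the equations for $u_1,u_2$ hold. Put $\omega=\tau-2\eta$.

\medbreak
{\bf 1. The case $d=2$.} Let $\mathbf e=(\cos my,-\sin my)$, so that $\D_y\mathbf e=-m\mathbf e^\perp$ and $\D_y\mathbf e^\perp=m\mathbf e$. Take $\psi=1$ and $v=v'\mathbf e+v''\mathbf e^\perp$, with $v',v''$ constant. With $b=\delta\tau$, the remaining equations are
$$
\begin{aligned}
\omega v'+2imv''+b&=0,& \omega v''-2imv'-b&=0,\\
-\omega+bv''&=0,& \tau^2-\xi^2-\eta^2+\tau bv'&=0 .
\end{aligned}
$$
They are solved by $v''=\omega/b$ and $v'=i(b^2-\omega^2)/(2mb)$, provided that
\begin{equation}\label{disp2}
\omega^3-(b^2+4m^2)\omega+2imb^2=0,\qquad
\xi^2=\tau^2-\eta^2+i\tau\,\frac{b^2-\omega^2}{2m}.
\end{equation}

\medbreak
{\bf 2. The case $d=3$.} Here we use Gaussian modes, in the spirit of the linear example of \cite{Me3}. Let $b=\beta\tau$, with $\re b>0$, and $D_z=-i\D_z$. On our modes, $Y$ acts as $i(D_z,bz)$. Take $\psi=e^{-bz^2/2}$. The equation for $v$ gives
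$$v=-\frac{bz}\omega\,(1+i,\ 1-i)\,\psi .$$
Since $D_z(z\psi)=-i(1-bz^2)\psi$, we get
$$-bz\,v_1+D_zv_2=\frac{(1+i)b}\omega\,\psi,\qquad D_zv_1+bz\,v_2=-\frac{(1-i)b}\omega\,\psi .$$
The last and the first equations of \eqref{L} therefore hold provided that
\begin{equation}\label{disp3}
\omega^2=(1+i)b,\qquad\xi^2=\tau^2-\eta^2+i\tau\omega .
\end{equation}

\subsection{Solution of the dispersion relations}

Put $\epsilon=m/\lambda$ and, for $s\in[-1,1]$,
$$\eta=\lambda+ms,\qquad\omega=m\hat\omega,\qquad\tau=2\lambda+m\hat\tau,\qquad\xi=\sqrt3\,\lambda+m\hat\xi .$$
Thus $\hat\tau=2s+\hat\omega$ and $\tau/\lambda=2+\epsilon\hat\tau$. The first equations of \eqref{disp2} and \eqref{disp3} become
$$
\begin{aligned}
d=2:&\quad\hat\omega^3-(\hat b^2+4)\hat\omega+2i\hat b^2=0,\qquad\hat b=\tfrac{\sqrt5}2(2+\epsilon\hat\tau);\\
d=3:&\quad\hat\omega^2=(1+i)\beta(2+\epsilon\hat\tau).
\end{aligned}
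$$
At $\epsilon=0$ they have the simple roots $\hat\omega_0=i$ and $\hat\omega_0=(2\sqrt2\,\beta)^{1/2}e^{i\pi/8}$ respectively. These extend to smooth functions $\hat\omega(s,\epsilon)$ for small $\epsilon$.

The second equations both read $\xi^2=\tau^2-\eta^2+i\tau m\hat R$, with $\hat R=(\hat b^2-\hat\omega^2)/2$ if $d=2$ and $\hat R=\hat\omega$ if $d=3$. Dividing by $\lambda^2$ and taking the square root near $\sqrt3$, we obtain a smooth function $\hat\xi(s,\epsilon)$ with
$$\hat\xi(s,0)=\sqrt3\,s+\frac{2\hat\omega_0+i\hat R_0}{\sqrt3},\qquad \hat R_0=3\ \ (d=2),\quad\hat R_0=\hat\omega_0\ \ (d=3).$$
At $\epsilon=0$ we therefore have $\im\hat\tau=\im\hat\omega_0>0$, and
$$\frac{\im\hat\xi}{\im\hat\tau}=\frac5{\sqrt3}\quad(d=2),\qquad\frac{\im\hat\xi}{\im\hat\tau}=\frac{3+\sqrt2}{\sqrt3}\quad(d=3).$$
Both ratios lie in $(1,3)$, and this persists for small $\epsilon$. Writing
$$t\,\im\hat\tau+x\,\im\hat\xi=\big(\im\hat\tau-\tfrac3{10}\im\hat\xi\big)t+\im\hat\xi\,\big(x+\tfrac3{10}t\big),$$
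we conclude that, uniformly in $s$ and $\epsilon$,
\begin{equation}\label{decay}
\big|e^{i(\hat\tau t+\hat\xi x)}\big|\le e^{-c(t+|x|)}\qquad\text{on }\Omega .
\end{equation}

\subsection{Superposition}

Let $\widehat W(s,\epsilon;\mathbf x)=W(\mathbf x/m)$. If $d=2$, then $v'=i(\hat b^2-\hat\omega^2)/(2\hat b)$ and $v''=\hat\omega/\hat b$, so $\widehat W$ and all its derivatives are uniformly bounded. If $d=3$, the functions $\psi$ and $bz/\omega$ become
$$e^{-\beta(2+\epsilon\hat\tau)z^2/2}\qquad\text{and}\qquad\beta(2+\epsilon\hat\tau)z/\hat\omega ,$$
so $\widehat W$ and its derivatives have, in addition, uniform Gaussian decay in $z$.

Choose $\varrho\in C_0^\infty((-1,1))$ with integral $1$, and put
$$\Theta(\mathbf x)=\int\varrho(s)\,e^{i(\hat\tau t+\hat\xi x+sy)}\,\widehat W(s,\epsilon;\mathbf x)\,ds .$$
Then $e^{i\lambda(2t+\sqrt3x+y)}\Theta(m\mathbf x)$ is a superposition of exact modes. The first component of $\Theta(0)$ is $1$, and $\nabla\Theta$ is uniformly bounded on the unit ball. Integrate by parts $k$ times in $s$, against the factor $e^{isy}$. Each derivative of $e^{i(\hat\tau t+\hat\xi x)}$ costs a factor $C(1+t+|x|)$, which is absorbed by \eqref{decay}. On $\Omega$ we obtain
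$$|\Theta|\le C_k(1+|y|)^{-k}\,e^{-c'(t+|x|+z^2)},$$
with $z$ omitted if $d=2$. This completes the proof of Lemma \ref{packet}. \qed

\end{document}
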